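# The Price of Additive Degree Guarantees in Sortation and Directed Network Design

Claude

*Autonomous unpublished manuscript*

**Abstract.** A cheapest single-source sortation plan under facility capacities is a minimum-cost arborescence with bounded out-degrees. For undirected spanning trees, optimal cost is attainable while exceeding each degree bound by one. For arborescences, previous algorithms either exceed the bounds by a multiplicative factor or lose a factor in cost that can be linear in the number $n$ of nodes. We show that the price of an additive guarantee is polylogarithmic. We give a polynomial-time algorithm with additive error $8$ and cost ratio $O(\log n\log\log\log n)$. We also prove that ratio $(\log n)^{1/2-\epsilon}$ is impossible with any constant additive error, unless NP has quasi-polynomial-time algorithms. With additive error $n^\delta$ we achieve ratio $O(1/\delta)$, which is optimal up to a factor $O(\log(1/\delta))$ unless P = NP.

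## 1 Introduction

A parcel facility needs one *sort point* for each downstream facility to which it dispatches containers, and it has room for only a limited number of them. Van Dyk, Klause, Koenemann and Megow [20] modeled this as the choice of a digraph of small out-degree that connects sources to their sinks. They solved the single-source case on trees, which reduces to finding a low-degree arborescence in an acyclic digraph. The directions they left open include arbitrary networks, capacities that vary between nodes, and other objectives.

This paper treats these three directions together, for a source that ships to every facility. Each possible sort point has a cost, and the planner chooses the routes, as in the routing variant of [8]. The resulting problem is the directed counterpart of the minimum bounded-degree spanning tree problem. There, Goemans [9] and Singh and Lau [17] showed that a constant amount of extra capacity per node suffices to attain the optimal cost. We ask what extra capacity buys in a directed network.

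**A formal model.** An instance consists of a loopless digraph $D=(N,A)$ on $n$ nodes, a root $r$ with no entering arc, costs $c:A\to\mathbb Q_{\ge0}$, and bounds $b:N\to\mathbb Z_{\ge0}$. An *arborescence* is a spanning tree directed away from $r$. The *excess* of an arborescence $T$ is $\max_v(\deg^+_T(v)-b(v))$.

**min-cost-BDA** (bounded-degree arborescence): find an arborescence of minimum cost among those with excess at most $0$.

Let OPT denote this minimum. An *$(\alpha,K)$-approximation* returns an arborescence of cost at most $\alpha\cdot\mathrm{OPT}$ and excess at most $K$. By Edmonds' theorem [5], the convex hull of the arborescences is
$$\mathcal P=\{x\ge0:\ x(\delta^-(v))=1\ \ \forall v\ne r,\quad x(\delta^-(S))\ge1\ \ \forall\,\emptyset\ne S\subseteq N-r\}.$$
The natural relaxation has value
$$\mathrm{LP}=\min\{c(x):x\in\mathcal P,\ x(\delta^+(v))\le b(v)\ \ \forall v\}\le\mathrm{OPT}.$$
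We assume that it is feasible, which can be tested in polynomial time.

We write $T_v$ for the node set of the subtree of $T$ rooted at $v$, and $f(W)=\sum_{v\in W}f(v)$ for a function $f$ on nodes. Logarithms are binary, and iterated logarithms are taken to be at least $1$.

### 1.1 Our results

We first show that the Singh–Lau theorem has no directed analogue, even if both of its constants are replaced by arbitrary ones.

**Theorem 1.** *There is a constant $c_0>0$ such that the following hold for min-cost-BDA.*

*(a) For every fixed $\delta\in(0,1/6]$, there is no polynomial-time $\big(\frac{c_0}{\delta\log(1/\delta)},\,n^\delta\big)$-approximation unless $\mathrm P=\mathrm{NP}$.*

*(b) There is no polynomial-time $\big(\frac{c_0\sqrt{\log n}}{(\log\log n)^{3/2}},\,2^{\sqrt{\log n}}\big)$-approximation unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{\mathrm{polylog}\,n})$.*

Our first algorithm nearly matches part (a).

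**Theorem 2.** *Given an integer $1\le d\le\lceil\log n\rceil$, one can find in polynomial time an arborescence of cost at most $3d\cdot\mathrm{LP}$ and excess at most $13d\,n^{1/d}$.*

Thus a constant cost ratio is possible with excess $n^\delta$ for every fixed $\delta>0$. It is impossible with excess $n^{o(1)}$ unless P = NP. Our main algorithmic result brings the excess down to an absolute constant.

**Theorem 3.** *One can find in polynomial time an arborescence of cost $O(\log n\log\log\log n)\cdot\mathrm{LP}$ and excess at most $8$.*

Both algorithms are deterministic. To our knowledge, the best previous cost ratio with constant excess was $O(\max_v b(v))$, which follows from [2] and can be linear in $n$.

The algorithm for Theorem 3 repeatedly buys a cheap set of paths that weakens every *witness set* lower bound at once. It then computes a new arborescence inside the purchased subgraph, ignoring costs. Each round removes a constant fraction of the error above $8$, so the errors of different rounds do not add up.

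We also determine the strength of the relaxation over a wide range of additive errors.

**Corollary 4.** *For $\log^2n\le K\le n^{1/3}$, the worst-case ratio between the cost of a cheapest arborescence of excess at most $K$ and $\mathrm{LP}$ is $\Theta(\log n/\log K)$. For fixed $K\ge8$, it lies between $\Omega(\log n/\log\log n)$ and $O(\log n\log\log\log n)$.*

### 1.2 Related work

Fürer and Raghavachari [7] approximated the minimum degree of an undirected spanning tree to within one; see [3] for recent faster algorithms. With costs, Goemans [9] obtained optimal cost with additive error two, and Singh and Lau [17] reduced the error to one.

For arborescences without costs, local search gives degree $O(\Delta^*+\log n)$, where $\Delta^*$ is the optimal degree [4, 13]. Bansal, Khandekar and Nagarajan [2] obtained excess two by iterative relaxation.

With costs, Lau, Naor, Salavatipour and Singh [14] lose constant factors in both cost and degree. For $\epsilon\in(0,1/2)$, the algorithm of [2] has cost at most $\mathrm{LP}/\epsilon$ and out-degrees at most $\lceil b(v)/(1-\epsilon)\rceil+4$. An integrality gap in [2] shows that this trade-off is tight for the relaxation when $\epsilon$ is constant. That gap does not rule out algorithms based on other lower bounds, nor a polylogarithmic ratio with constant excess. For directed Steiner trees, Guo et al. [10] lose polylogarithmic factors in both cost and degree in quasi-polynomial time.

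Ganian, Hoang and Wietheger [8] studied the parameterized complexity of sortation. We credit individual techniques where they are used.

## 2 Hardness

We first encode monotone Boolean formulas as networks. We then use degree bounds to impose a covering requirement on every level of a deep formula.

### 2.1 Networks from gate trees

A *gate tree* is a rooted tree whose leaves are *inputs* and whose other vertices are AND or OR gates. An assignment to the inputs makes every vertex true or false.

Its *network* has a root $r$, two nodes $g^{in},g^{out}$ for each vertex $g$, and a further node $w_g$ for each gate $g$. The arcs are as follows, where $g_1,\dots,g_p$ are the children of $g$.

- An input $g$ has the arc $g^{in}g^{out}$, of cost $1$. All other arcs have cost $0$.
- An AND gate has the arcs $g^{in}g_1^{in}$ and $g_p^{out}g^{out}$, and the arcs $g_i^{out}g_{i+1}^{in}$ for $i<p$.
- An OR gate has the arcs $g^{in}g_i^{in}$ and $g_i^{out}g^{out}$ for all $i$.
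- Every gate also has the arc $g^{out}w_g$, and the arcs $g^{out}g_i^{in}$ and $w_gg_i^{out}$ for all $i$. We call $w_gg_i^{out}$ the *bypass* of $g_i$.
- The root has arcs to $g^{in}$ and $g^{out}$ for the top gate $g$.

We allow additional *sinks*, which have no leaving arcs and are entered only from nodes $w_g$. A node with no stated bound has bound $n$.

**Lemma 5.** *(a) Let $T$ be an arborescence, and make an input true exactly when its arc is in $T$. Then $T$ contains the bypass of every false vertex other than the top gate.*

*(b) Fix an assignment, and delete the arcs of false inputs and the bypasses of true vertices. Every node other than the sinks remains reachable from $r$.*

**Proof.** (a) Let $N_g$ consist of the nodes created for $g$ and its descendants, without the sinks. We claim that if $T$ contains a $g^{in},g^{out}$-dipath inside $N_g$, then $g$ is true. This is clear for an input.

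For a gate, the path uses no arc leaving $g^{out}$, so it avoids $w_g$. It can therefore enter $N_{g_i}$ only at $g_i^{in}$, and it can leave $N_{g_i}$ only from $g_i^{out}$. It traverses all children of an AND gate, and some child of an OR gate. The claim follows by induction.

If $T$ omits the bypass of $g$, then its $r,g^{out}$-dipath last enters $N_g$ at $g^{in}$. Hence $g$ is true.

(b) By induction from the inputs, a $g^{in},g^{out}$-dipath survives for every true $g$. Now proceed from the top. If $g^{out}$ is reachable, so are $w_g$ and every $g_i^{in}$. Then $g_i^{out}$ is reached by its bypass if $g_i$ is false, and from $g_i^{in}$ otherwise. ∎

AND gates alone give an integrality gap. The example is a variant of the one in [2].

**Proposition 6.** *For all integers $d,K\ge1$, there is an instance with at most $7(2dK)^d$ nodes in which every arborescence of excess at most $K$ costs at least $(d/3)\,\mathrm{LP}$.*

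**Proof.** Let $k=2dK$. Take a complete $k$-ary tree of AND gates of depth $d$, and set $b(w_g)=k-2K$.

By Lemma 5(b), some arborescence uses no bypass and costs at most $k^d$, and another costs $0$. Giving them weights $1/d$ and $1-1/d$ shows that $\mathrm{LP}\le k^d/d$.

If $T$ has excess at most $K$, every gate has at least $K=k/(2d)$ true children by Lemma 5(a). All children of a true gate are true. The fraction of false inputs is thus at most $(1-\frac1{2d})^d<2/3$, and $c(T)\ge k^d/3$. ∎

### 2.2 The reduction

We use two standard facts.

1. There is a constant $\eta\in(0,1/3)$ for which the following is NP-hard [12]. Given a 3-CNF formula $\varphi$ with three distinct variables per clause, distinguish whether $\varphi$ is satisfiable or *far*. Here far means that every assignment falsifies at least a $3\eta$ fraction of the clauses.

2. For each $d\ge2$ there is an integer $q=d^{O(1)}$ with the following property. On any nonempty finite set, one can efficiently construct a directed multigraph, with loops allowed, in which all in- and out-degrees are $q$ and the following holds. For subsets $S,S'$ of densities $\alpha,\alpha'$, the fraction of arcs with tail in $S$ and head in $S'$ is at least
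$$\alpha\alpha'-\lambda\sqrt{\alpha\alpha'},\qquad\text{where }\lambda=\tfrac1{2d+2}.\tag{1}$$
This is the expander mixing lemma for an $O(\log d)$-th power of an explicit constant-degree expander [1].

Fix integers $d\ge2$ and $K\ge1$. Let $\varphi$ have $m$ clauses, and let $I$ be its set of $3m$ clause–variable incidences. The *players* are the clauses and the variables occurring in them. The *options* of a clause are its seven satisfying assignments, and those of a variable are its two values. Put
$$k=2K(5q)^d,\qquad M=2k|I|.$$

**The gate tree.** The top gate is a *hub* of level $0$. Hubs of level $d$ are inputs. A hub of level $j<d$ is the AND of $k$ *blocks*, each of the form
$$\bigwedge_{\text{players }p}\ \ \bigvee_{\text{options of }p}\ \ \bigwedge_{e\in I\text{ containing }p}(\text{a new hub of level }j+1).$$
These $9k|I|\le5M$ new hubs are its *successors*. A successor has a block index $i\in[k]$, an incidence $e$, and a side (clause or variable). It also has a bit $\beta$, the value that its option gives to the variable of $e$.

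A *selection* at a hub chooses one option for each player in each block. It selects the $M$ successors below the chosen options: for each pair $(i,e)$, one on each side. A *strategy* from a hub $y$ makes a selection at $y$, then at every selected successor, and so on.

**Keys.** Let $\Gamma_0$ be a singleton. Given $\Gamma_t$, let $E_t$ be the arc set of the multigraph on $\Gamma_t$ from fact 2, and put
$$\Gamma_{t+1}=[k]\times I\times\{0,1\}\times E_t.$$
Then $|\Gamma_t|=(Mq)^t$. For a successor $y'$ with data $(i,e,\beta)$ and a set $S\subseteq\Gamma_t$, define
$$L_{y'}(S)=\begin{cases}\{(i,e,\beta,a):a\in E_t\text{ has its tail in }S\}&\text{on the clause side,}\\ \{(i,e,1-\beta,a):a\in E_t\text{ has its head in }S\}&\text{on the variable side.}\end{cases}$$
This map preserves unions and multiplies cardinalities by $q$.

For a hub $z$ lying $t$ levels below a hub $y$, define $\Gamma(y,z)\subseteq\Gamma_t$ by
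$$\Gamma(z,z)=\Gamma_0,\qquad\Gamma(y,z)=L_{y'}(\Gamma(y',z)),$$
where $y'$ is the successor of $y$ on the way to $z$. The *keys* of a hub $z$ of level $j$ are the $q^j$ elements of $\Gamma(\text{top gate},z)\subseteq\Gamma_j$.

**The instance.** Take the network of the gate tree. For each $j<d$, add $k/q^j$ sinks for every element of $\Gamma_j$. This gives $kM^j$ sinks of level $j$. For each hub $z$ of level $j<d$, add zero-cost arcs from $w_z$ to the $k$ sinks belonging to its keys, and set $b(w_z)=k$.

Thus $w_z$ divides its capacity between $k$ bypasses and $k$ sinks. Making all inputs true shows that the instance is always feasible.

### 2.3 Analysis

The *$t$-coverage* of a strategy from $y$ is the density in $\Gamma_t$ of $\bigcup_z\Gamma(y,z)$, where $z$ ranges over the hubs of the strategy $t$ levels below $y$. We show that it decays like $1/t$ when $\varphi$ is far. The idea of obtaining such decay by recursive composition comes from Halperin and Krauthgamer [11]. The complementary bits are a special case of the set systems of [16].

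**Lemma 7.** *If $\varphi$ is satisfiable, the strategy that always follows a satisfying assignment has $t$-coverage $1$. If $\varphi$ is far, every strategy has $t$-coverage at most $f_t:=1/(1+\eta t/4)$.*

**Proof.** Both statements hold for $t=0$. For the step to $t+1$, fix $(i,e)$ and consider the elements of $\Gamma_{t+1}$ that begin with $(i,e)$. They form two halves, according to their third coordinate. Let $S,S'\subseteq\Gamma_t$ be the sets covered by the strategies from the two selected successors.

If the bits of these successors agree, then $S$ and $S'$ are mapped into different halves. The covered fraction is then the average of their densities. This proves the first statement.

Now let $\varphi$ be far. By induction, $S$ and $S'$ have densities $\alpha,\alpha'\le f_t$. If the bits agree, the covered fraction is at most $f_t$. If they disagree, both sets are mapped into the same half. By (1), the covered fraction is then at most
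$$\tfrac12\big(\alpha+\alpha'-\alpha\alpha'+\lambda\sqrt{\alpha\alpha'}\big)\le f_t-\tfrac12f_t^2+\tfrac12\lambda f_t\le f_t-\tfrac14f_t^2.$$
Here we used that the left side increases in $\alpha$ and in $\alpha'$, and that $\lambda\le f_t/2$.

In each block, the options of the variables falsify at least a $3\eta$ fraction of the clauses. So the bits disagree on at least an $\eta$ fraction of $I$. The $(t+1)$-coverage is therefore at most
$$f_t(1-\eta f_t/4)\le\frac{f_t}{1+\eta f_t/4}=f_{t+1}.\qquad∎$$

**Proposition 8.** *If $\varphi$ is satisfiable, then $\mathrm{OPT}\le M^d$. If $\varphi$ is far, every arborescence of excess at most $K$ costs $\Omega(d/\log d)\cdot M^d$.*

**Proof.** Suppose $\varphi$ is satisfiable. Take the strategy of Lemma 7 from the top gate, and make exactly its $M^d$ inputs true. All its hubs and their blocks are then true.

For a hub $z$ of level less than $d$, keep only the arcs from $w_z$ to sinks if $z$ is in the strategy. Otherwise keep only the bypasses leaving $w_z$. Delete the arcs of false inputs. All bounds now hold, and Lemmas 5(b) and 7 show that every node is reachable.

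Suppose $\varphi$ is far, and let $T$ have excess at most $K$. Define truth values as in Lemma 5(a). Let $\tau_jM^j$ be the number of true hubs of level $j$, so that $c(T)=\tau_dM^d$. For $j<d$, let $\gamma_j$ be the fraction of $\Gamma_j$ formed by their keys.

A true block contains at least $M/k$ true successors. Hence the hubs of level $j$ have at most $kM^j\tau_{j+1}$ true blocks. Exactly $kM^j\tau_j$ of these belong to true hubs.

By Lemma 5(a), the number of sinks served by $w_z$ is at most $K$ plus the number of true blocks of $z$. At least $(1-\gamma_j)kM^j$ sinks must be served by false hubs of level $j$. There are at most $(5M)^j$ such hubs, so
$$(1-\gamma_j)kM^j\le kM^j(\tau_{j+1}-\tau_j)+K(5M)^j.$$
By the choice of $k$,
$$\tfrac12\le\gamma_j+\tau_{j+1}-\tau_j.\tag{2}$$

Next we bound $\gamma_j$. At each true hub of level less than $d$, fix a selection of true successors. Call a true hub *fresh* if it is not selected. With $\tau_{-1}=0$, there are $(\tau_i-\tau_{i-1})M^i$ fresh hubs of level $i$. In particular, $\tau_i$ is nondecreasing.

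Every true hub belongs to the strategy from a fresh hub. Consider the strategy from a fresh hub of level $i\le j$. By Lemma 7, its hubs of level $j$ have at most
$$q^if_{j-i}|\Gamma_{j-i}|=f_{j-i}M^{-i}|\Gamma_j|$$
distinct keys. Therefore $\gamma_j\le\sum_{i\le j}(\tau_i-\tau_{i-1})f_{j-i}$. Summing (2) over $j<d$ gives
$$\frac d2\le\tau_d\Big(1+\sum_{t<d}f_t\Big)=\tau_d\cdot O(\log d).\qquad∎$$

**Proof of Theorem 1.** The instance has $M^d\le n=O((5M)^d)$, where $M=12mK(5q)^d$. It can be built in time polynomial in $n$.

For (a), take $d=\lfloor1/(3\delta)\rfloor$ and $K=m$. For large $m$ we have $n\le m^{3d}$, so the reduction is polynomial and $K\ge n^\delta$.

For (b), take $d=\lceil\log m\rceil$ and $K=d^d$. Then $\log n=\Theta(d^2\log d)$, so the reduction is quasi-polynomial. For large $m$ we have $K\ge2^{\sqrt{\log n}}$, and $d/\log d=\Theta(\sqrt{\log n}/(\log\log n)^{3/2})$.

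In both cases, Proposition 8 gives the claimed gap. ∎

## 3 Combinatorial lower bounds

In this section we ignore costs. Let $H$ be a spanning subgraph of $D$ in which every node is reachable from $r$.

**Definition 9 (Blocked set).** Let $W\subseteq N$. A nonempty set $C\subseteq N\setminus(W\cup\{r\})$ is *$W$-blocked* if every arc of $H$ entering $C$ has its tail in $W$. Let $\kappa_H(W)$ be the maximum number of pairwise disjoint $W$-blocked sets.

Every arborescence $T\subseteq H$ satisfies $\deg_T^+(W)\ge\kappa_H(W)$. This is essentially the witness set bound of Krishnan and Raghavachari [13].

We need an approximate converse. Its conclusion resembles the additive-two theorem of [2], but it assumes only the witness inequalities, rather than feasibility of the relaxation. The decomposition in the proof is a loop nesting forest, as in Tarjan [19].

**Lemma 10.** *Let $\beta:N\to\mathbb Z_{\ge0}$ satisfy $\kappa_H(W)\le\beta(W)$ for all $W\subseteq N$. Then one can find in polynomial time an arborescence $T\subseteq H$ with $\deg^+_T(v)\le\beta(v)+2$ for all $v$.*

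**Proof.** We assign a strongly connected set $Z_v\ni v$ to every $v\ne r$. For each strong component of $H$ other than $\{r\}$, choose any node $v$ in it and name the component $Z_v$.

Recursively, for each strong component $Z'$ of $H[Z_v-v]$, choose an arc from $Z'$ to $Z_v\setminus Z'$. Such an arc exists because $H[Z_v]$ is strongly connected. If its tail is $v'$, set $Z_{v'}=Z'$ and call it the *exit arc* of $v'$. The sets form a laminar family, and every node has at most one exit arc.

Order the nodes by listing the strong components of $H$ topologically, starting with $r$. Within $Z_v$, list $v$ first, followed by the strong components of $H[Z_v-v]$ in topological order, recursively. Two properties hold.

- **(P1)** *Every node of $Z_v$ reaches $v$ along exit arcs.* By induction, a node in a component $Z_{v'}$ of $H[Z_v-v]$ reaches $v'$. The exit arc of $v'$ leads to $v$ or to a later component.
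- **(P2)** *If an arc of $H$ with tail $u$ enters $Z_v$, then $u$ precedes $v$.* Let $Z$ be the largest set of the family that contains $Z_v$ but not $u$. Either $u$ lies in a component listed before $Z$, or $Z$ is a component of $H[Z_u-u]$.

We next choose an arc $e_v$ of $H$ entering each $Z_v$, so that every node $u$ is the tail of $e_v$ for at most $\beta(u)+1$ nodes $v$. This is a bipartite matching problem with capacities, and we verify Hall's condition.

Let $\mathcal U$ be any subfamily, and let $W$ be the set of tails of arcs entering its members. Say that $Z\in\mathcal U$ *owns* the nodes of $Z$ that lie in no smaller member of $\mathcal U$.

Suppose $Z\in\mathcal U$ is not minimal. Among the members $Z_y\subsetneq Z$ of $\mathcal U$, take the one with $y$ earliest. Some arc enters $Z_y$ from a node $u\in Z$. Then $u\in W$, and $u$ precedes $y$ by (P2). So $Z$ owns $u$.

Consequently, a member that owns no node of $W$ is minimal and $W$-blocked. Minimal members are disjoint, and no node has two owners. Hence
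$$|\mathcal U|\le\kappa_H(W)+|W|\le\beta(W)+|W|,$$
which is Hall's condition.

The exit arcs and the arcs $e_v$ form a subgraph with out-degrees at most $\beta+2$. By (P1), (P2) and induction along the order, every node is reachable from $r$ in it. Return any arborescence of this subgraph. ∎

Both algorithms also use the following counting fact.

**Lemma 11.** *Let $T$ be an arborescence and $U\subseteq N$. At most $|U|$ nodes $v$ have their parent in $U$ and satisfy $T_v\cap U\ne\emptyset$.*

**Proof.** Map $v$ to a node $u\in T_v\cap U$ closest to $v$. The parent of $v$ is the nearest proper ancestor of $u$ in $U$, and $v$ is its child on the way to $u$. So the map is injective. ∎

## 4 Trading cost against additive error

A *branching* is an acyclic arc set with at most one arc entering each node. Its *orphans* are the nodes other than $r$ with no entering arc. For an arc set $B$, let $c_B$ be $0$ on $B$ and equal to $c$ elsewhere.

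Fix an integer $\ell\ge1$. In each round we divide the number of orphans by $\ell$, at cost $3\,\mathrm{LP}$ and with $O(\ell)$ additional capacity per node.

### 4.1 Confining the changes to few nodes

Let $B$ be a branching with $k$ orphans. Let $b'$ be an integer vector with $b'\ge b$ and $b'\ge\deg_B^+$. Consider the program
$$\min\ y(A\setminus B)\quad\text{s.t.}\quad y\in\mathcal P,\quad c_B(y)\le\mathrm{LP},\quad y(\delta^+(u))\le b'(u)+\ell+1\ \ \forall u.\tag{3}$$
An optimum of the natural relaxation is feasible for (3). Let $y$ be optimal for (3), let $J$ be the set of nodes whose degree constraint is tight, and put
$$Z=J\cup\{u:y(\delta^+(u)\setminus B)\ge\ell+1\}.$$

**Lemma 12.** $|Z|\le k/\ell$.

**Proof.** Call an arc *marked* if it is outside $B$ or has its tail in $J$. Write $y$ as a convex combination of arborescences, and let $F$ be one of positive weight. Let $\mu(u)$ be the number of marked arcs of $F$ leaving $u$, and let $U=\{u:\mu(u)\ge1\}$.

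By Lemma 11, at most $|U|$ marked arcs $uv\in F$ have $F_v\cap U\ne\emptyset$. Consider any other marked arc $uv\in F$. We claim that $v$ is an orphan of $B$, or that its parent in $B$ lies in $J$.

Suppose instead that $pv\in B$ with $p\notin J$. This arc is unmarked, so it differs from $uv$, and $uv\notin B$. The subtree of $F$ at $v$ uses only arcs of $B$. Since $B$ is acyclic, $p\notin F_v$. Hence $F-uv+pv$ is an arborescence.

Shift a small weight from $F$ to this arborescence. This does not increase $c_B(y)$, and it can increase the degree only at $p$, whose constraint is slack. It decreases the objective of (3), a contradiction.

The claim gives
$$\sum_{u\in Z}(\mu(u)-1)\le\sum_{u\in U}(\mu(u)-1)\le k+\deg_B^+(J).$$
Now average over $F$. The average of $\mu(u)-1$ is at least $\deg^+_B(u)+\ell$ for $u\in J$, and at least $\ell$ for $u\in Z\setminus J$. Thus $\ell|Z|\le k$. ∎

### 4.2 Rounding

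The nodes outside $Z$ can afford a multiplicative error on their new arcs. We avoid any error on $Z$ by temporarily moving the tails of its leaving arcs to $r$. The next lemma adapts the iterative rounding and token arguments of [2, 14, 15] to this situation.

**Lemma 13.** *Consider a rooted digraph with nonnegative costs $c'$, possibly with parallel arcs. Suppose its arcs are partitioned into:*

- *free arcs, of cost $0$;*
- *root groups, each with an integer capacity and consisting of arcs leaving $r$;*
- *ordinary groups of capacity $\ell+1$, each consisting of arcs with a common tail, with at most one such group per tail.*

*Suppose $y\ge0$ obeys all capacities and satisfies $y(\delta^-(S))\ge1$ for all nonempty $S\subseteq N-r$. Then one can find in polynomial time an arborescence of cost at most $3c'(y)$ that obeys the capacities of the root groups and uses at most $3\ell+7$ arcs of each ordinary group.*

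**Proof.** Maintain a set $F$ of chosen arcs, initially the free arcs, and a set $R$ of undecided arcs, initially all others. Let $\mathcal S$ be the family of nonempty subsets of $N-r$ entered by no arc of $F$.

Compute an extreme point $x\in\mathbb R^R_{\ge0}$ minimizing $c'$, subject to the current capacities and to $x(\delta^-(S))\ge1$ for $S\in\mathcal S$. The cut constraints can be separated by minimum cut computations. Apply one of the following steps, and repeat until $R=\emptyset$.

1. Delete an arc with $x_e=0$.
2. Move a root-group arc with $x_e\ge1$ to $F$, and lower its group's capacity by $1$.
3. Move an ordinary arc with $x_e\ge1/3$ to $F$. If its group is still constrained, lower its capacity by $1/3$.
4. Drop the constraint of an ordinary group with at most four arcs in $R$.

The restriction of $x$ remains feasible after each step. Thus the final set $F$ contains an arborescence, costs at most $3c'(y)$, and obeys the root capacities. It has at most $3(\ell+1)+4$ arcs from each ordinary group.

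It remains to show that some step applies while $R\neq\emptyset$. Suppose none does. The family $\mathcal S$ is closed under union and intersection of intersecting members. Standard uncrossing [15] therefore gives a laminar family $\mathcal L$ of tight sets and a family $\mathcal G$ of tight groups whose constraint vectors form a basis of $\mathbb R^R$. In particular,
$$|R|=|\mathcal L|+|\mathcal G|.\tag{4}$$
We give each arc of $R$ one token and redistribute the tokens.

*Sets.* Let $S\in\mathcal L$ have $t$ children in $\mathcal L$. Let $X_S$ be the arcs of $R$ entering $S$ but no child, and let $Y_S$ be those entering a child but not $S$. Then $x(X_S)-x(Y_S)=1-t$. Linear independence gives $X_S\cup Y_S\ne\emptyset$.

An arc lies in at most one set $X_S$ and at most one set $Y_S$. Root-group arcs lie in no $Y_S$. Let $e\in X_S$ give $x_e$ to $S$, and let $e\in Y_S$ give $1-x_e$ to $S$. Then $S$ receives the positive integer $|Y_S|+1-t$. It keeps one token and divides the remaining $|Y_S|-t$ equally among the arcs of $Y_S$.

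*Root groups.* Each root-group arc still holds at least $1-x_e$. It gives $1-x_e$ to its group if that group is in $\mathcal G$. Since the capacity is integral and tight, such a group receives a positive integer.

*Ordinary groups.* An ordinary arc in no $Y_S$ still holds more than $2/3$. An arc in $Y_S$ holds at least $1-t/|Y_S|$, and there are three cases.

- If $t\ge2$, then $|Y_S|/3>x(Y_S)\ge t-1\ge t/2$. The arc holds more than $1/3$.
- If $t=1$ and $|Y_S|\ge2$, it holds at least $1/2$.
- If $t=|Y_S|=1$, then $S$ is the smallest member of $\mathcal L$ containing its tail. This case occurs for at most one arc per tail.

An ordinary group in $\mathcal G$ has at least five arcs, so it can collect at least $4/3$.

Every member of $\mathcal L\cup\mathcal G$ now has at least one token. By (4), each has exactly one and nothing is left over. It follows that:

- $\mathcal G$ contains only root groups;
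- every ordinary arc lies in some $Y_S$, and so enters no maximal member of $\mathcal L$;
- every root-group arc lies in a group of $\mathcal G$ and enters a maximal member of $\mathcal L$.

The constraint vectors of the maximal members of $\mathcal L$ therefore have the same sum as those of $\mathcal G$. This contradicts linear independence. ∎

### 4.3 Algorithm

**Algorithm 1** (input: an instance and an integer $d$)

1. Set $\ell=\lceil n^{1/d}\rceil$, $B=\emptyset$ and $b'=b$.
2. While $B$ has an orphan:
   1. Solve (3) to obtain $y$ and $Z$.
   2. For each $u\in Z$, move the tails of the arcs of $\delta^+(u)$ to $r$. Make these arcs a root group of capacity $b'(u)+\ell+1$.
   3. For each $u\notin Z$, make $\delta^+_D(u)\cap B$ free and make $\delta^+_D(u)\setminus B$ an ordinary group.
   4. Apply Lemma 13 with costs $c_B$, restore the tails, and delete one arc from each directed cycle.
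   5. Let $B$ be the result, and add $3\ell+7$ to every entry of $b'$.
3. Return $B$.

**Proof of Theorem 2.** Moving tails to $r$ preserves the cut constraints, so Lemma 13 applies to $y$.

After the tails are restored, each node other than $r$ has exactly one entering arc. The directed cycles are therefore node-disjoint, and each contains a node of $Z$. By Lemma 12, the number of orphans drops from $k$ to at most $k/\ell$.

In the new branching, a node $u\in Z$ has out-degree at most $b'(u)+\ell+1$. Any other node gains at most $3\ell+7$ arcs. Thus the invariant $\deg_B^+\le b'$ is preserved. The cost of $B$ grows by at most $3c_B(y)\le3\,\mathrm{LP}$.

Since $(n-1)/\ell^d<1$, there are at most $d$ rounds. The final excess is at most $d(3\ell+7)\le13d\,n^{1/d}$. ∎

## 5 Constant additive error

We now start from an arborescence $T$ and reduce its excess. Fix an integer $h\ge1$. At each node, call the $h$ children with the largest subtrees *heavy*, or all children if there are fewer. The other children are *light*. This extends the heavy-light decomposition of [18].

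The subtree of a light child has at most a $1/(h+1)$ fraction of the nodes in its parent's subtree. Hence
$$\text{each node lies in }T_v\text{ for at most }\log_{h+1}n\text{ light nodes }v.\tag{5}$$

### 5.1 Buying detours

A *detour* for $v\ne r$ is a dipath in $D$ that ends at $v$, starts outside $T_v$, and has all its other nodes in $T_v$. The arc of $T$ entering $v$ is one example. Detours resemble the improvement paths of [4, 13]. Choosing paths by a matching, and then arguing by halving, goes back to [6]. Here a single matching serves subtrees at all depths.

**Lemma 14.** *One can find in polynomial time a detour $P_v$ for every light node $v$, such that each node $u$ starts at most $b(u)+1$ of them and*
$$\sum_{v\text{ light}}c_T(P_v)\le\log_{h+1}n\cdot\mathrm{LP}.$$

**Proof.** Form a bipartite graph that joins a light node $v$ to each node $u$ from which it has a detour. The cost of this edge is the least $c_T$-cost of such a detour, found by a shortest path computation. We compute a cheapest assignment of the light nodes with capacities $b+1$. Since the assignment polytope is integral, it suffices to exhibit a fractional assignment of the stated cost.

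Let $F$ be any arborescence. For $v\ne r$, let $Q_v$ be the part of the $r,v$-dipath in $F$ that begins at its last node outside $T_v$. This is a detour. Let $a_v\in T_v$ be its second node.

Process $N-r$ in order of increasing depth in $T$. If $v$ belongs to no chain yet, call $v$ a *leader*, and let the $v,a_v$-dipath in $T$ be a new *chain*. The chains are node-disjoint, because an earlier chain that meets $T_v$ must contain $v$.

Assign $Q_v$ to each leader $v$, and assign the entering arc of $T$ to every other node. Distinct leaders have distinct nodes $a_v$, so their detours begin with distinct arcs of $F$. A non-leader follows its parent on a chain, so each node has at most one non-leader child. Thus $u$ starts at most $\deg_F^+(u)+1$ detours.

Keep only the detours of light nodes. Every arc of $Q_v$ has its head in $T_v$. By (5), their total $c_T$-cost is at most $\log_{h+1}n\cdot c(F)$.

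Finally, write an optimum of the natural relaxation as a convex combination of arborescences $F$, and average these assignments. ∎

Rerouting along all detours could create cycles and large out-degrees. We use them instead to improve the witness inequalities.

**Lemma 15.** *Let $H$ be the union of $T$ and the detours from Lemma 14. For every $W\subseteq N$,*
$$2\kappa_H(W)\le\deg_T^+(W)+b(W)+(h+2)|W|.$$

**Proof.** Take $\kappa_H(W)$ disjoint $W$-blocked sets. Call a node a *$W$-child* if its parent in $T$ lies in $W$. There are $\deg_T^+(W)$ such nodes.

Start at any node of a blocked set $C$ and follow $T$ towards $r$. The last node before we first leave $C$ is a $W$-child. So $C$ contains a $W$-child. If it contains exactly one, say $v$, then $C\subseteq T_v$, and we call $v$ *lonely*. It follows that
$$2\kappa_H(W)\le\deg_T^+(W)+\#\{\text{lonely nodes}\}.$$

We count the lonely nodes $v$ in three classes.

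- At most $h|W|$ of them are heavy.
- At most $|W|$ of them have $T_v\cap W\ne\emptyset$, by Lemma 11.
- In the remaining case, $v$ is light and $T_v\cap W=\emptyset$. The detour $P_v$ starts outside $C$ and ends in $C$, so it contains a node of $W$. That node can only be its first. By Lemma 14, there are at most $b(W)+|W|$ such $v$.

Adding the three bounds proves the lemma. ∎

### 5.2 Algorithm

**Algorithm 2** (input: an integer $t\ge0$ and an arborescence $T$ of excess at most $8+t$)

1. While $t\ge1$:
   1. Set $h=\lceil t/2\rceil$, and form $H$ as in Lemma 15.
   2. Set $\beta(v)=b(v)+\lceil(t+h)/2\rceil+5$ for all $v$.
   3. Replace $T$ by the arborescence that Lemma 10 finds in $H$.
   4. Replace $t$ by $\lceil(t+h)/2\rceil-1$.
2. Return $T$.

**Proposition 16.** *Algorithm 2 returns an arborescence of excess at most $8$. It increases the cost by $O(\log n\log\log t_0)\cdot\mathrm{LP}$, where $t_0$ is the initial value of $t$.*

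**Proof.** Suppose $T$ has excess at most $8+t$ at the start of a round. Lemma 15 gives
$$\kappa_H(W)\le b(W)+\tfrac12(t+h+10)|W|\le\beta(W)$$
for all $W$, so Lemma 10 applies. The new excess is at most $\lceil(t+h)/2\rceil+7=8+t'$, where $t'$ is the new value of $t$. Moreover,
$$0\le t'\le\tfrac12(t+h-1)<\tfrac34t.$$
The algorithm therefore ends with excess at most $8$ after $\rho=O(\log(t_0+1))$ rounds.

The new arborescence lies in $H$. By Lemma 14, a round increases the cost by at most $\mathrm{LP}\cdot\log n/\log(h+1)$. In the $i$-th round from the end we have $t\ge(4/3)^{i-1}$, so $\log(h+1)=\Omega(i)$. The total increase is $O(\log n)\cdot\mathrm{LP}\cdot\sum_{i\le\rho}1/i$, as claimed. ∎

**Proof of Theorem 3.** Run Algorithm 1 with $d=\lceil\log n\rceil$. This gives cost $O(\log n)\cdot\mathrm{LP}$ and excess at most $26\lceil\log n\rceil$. Then run Algorithm 2 with $t=26\lceil\log n\rceil$. ∎

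One can also start Algorithm 2 from a minimum-cost arborescence, with $t=n$. This gives excess $8$ and ratio $O(\log n\log\log n)$. Beyond that first arborescence, it uses only shortest paths, strong components and bipartite matchings.

**Proof of Corollary 4.** Let $n$ be large and $\log^2n\le K\le n^{1/3}$. Theorem 2 with $d=\lceil4\log n/\log K\rceil$ gives excess at most $13K^{1/4}\log n\le K$. This proves the upper bound.

For the lower bound, use Proposition 6 with $d=\lfloor\log(n/7)/(2\log K)\rfloor$. Since $2dK\le K^2$, the instance has at most $n$ nodes. Pad it with zero-cost leaves attached to $r$.

For fixed $K\ge8$, use Theorem 3, and use Proposition 6 with $d=\Theta(\log n/\log\log n)$. ∎

The algorithm also handles networks in which every facility ships to every other.

**Corollary 17.** *Suppose a digraph has a strongly connected spanning subgraph of cost $C$ that obeys given in- and out-degree bounds. Then one can find in polynomial time such a subgraph of cost $O(\log n\log\log\log n)\cdot C$ that exceeds each bound by at most $9$.*

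**Proof.** Fix any root. Apply Theorem 3 with the out-degree bounds, ignoring the arcs entering the root. Do the same in the reversed digraph with the in-degree bounds. The union of the two trees is strongly connected. The first tree adds at most one to each in-degree, and the second adds at most one to each out-degree. ∎

## 6 Conclusion

In directed networks, a constant additive degree guarantee has a polylogarithmic price in cost. For excess $n^\delta$, the best ratio is $1/\delta$ up to a factor $O(\log(1/\delta))$, unless P = NP.

For constant excess, our bounds do not match. The best ratio lies between $(\log n)^{1/2-o(1)}$ and $(\log n)^{1+o(1)}$, unless NP has quasi-polynomial-time algorithms. By Corollary 4, lowering the upper exponent requires a stronger lower bound than the natural relaxation. We also do not know the smallest excess that permits a polylogarithmic ratio. Finally, our algorithms rely on free routing and on every node being a destination. They do not address general commodities with prescribed routes.

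## References

1. S. Arora and B. Barak. *Computational Complexity: A Modern Approach*. Cambridge University Press, 2009.
2. N. Bansal, R. Khandekar, and V. Nagarajan. Additive guarantees for degree-bounded directed network design. *SIAM J. Comput.*, 39, 2009.
3. S. Bhattacharya, E. Farokhnejad, T. Saranurak, and H. Wang. Faster algorithms for minimum degree spanning tree. arXiv:2607.11413, 2026.
4. R. Duan and T. Zhang. Purely combinatorial algorithms for approximate directed minimum degree spanning trees. arXiv:1707.05123, 2017.
5. J. Edmonds. Optimum branchings. *J. Res. Nat. Bur. Standards*, 71B, 1967.
6. M. Fürer and B. Raghavachari. An NC approximation algorithm for the minimum degree spanning tree problem. *Allerton Conference*, 1990.
7. M. Fürer and B. Raghavachari. Approximating the minimum-degree Steiner tree to within one of optimal. *J. Algorithms*, 17, 1994.
8. R. Ganian, H. P. Hoang, and S. Wietheger. Parameterized complexity of efficient sortation. *MFCS*, 2026.
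9. M. X. Goemans. Minimum bounded degree spanning trees. *FOCS*, 2006.
10. X. Guo, G. Kortsarz, B. Laekhanukit, S. Li, D. Vaz, and J. Xian. On approximating degree-bounded network design problems. *Algorithmica*, 84, 2022.
11. E. Halperin and R. Krauthgamer. Polylogarithmic inapproximability. *STOC*, 2003.
12. J. Håstad. Some optimal inapproximability results. *J. ACM*, 48, 2001.
13. R. Krishnan and B. Raghavachari. The directed minimum-degree spanning tree problem. *FSTTCS*, 2001.
14. L. C. Lau, J. Naor, M. R. Salavatipour, and M. Singh. Survivable network design with degree or order constraints. *SIAM J. Comput.*, 39, 2009.
15. L. C. Lau, R. Ravi, and M. Singh. *Iterative Methods in Combinatorial Optimization*. Cambridge University Press, 2011.
16. C. Lund and M. Yannakakis. On the hardness of approximating minimization problems. *J. ACM*, 41, 1994.
17. M. Singh and L. C. Lau. Approximating minimum bounded degree spanning trees to within one of optimal. *J. ACM*, 62, 2015.
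18. D. D. Sleator and R. E. Tarjan. A data structure for dynamic trees. *J. Comput. Syst. Sci.*, 26, 1983.
19. R. E. Tarjan. Edge-disjoint spanning trees and depth-first search. *Acta Informatica*, 6, 1976.
20. M. Van Dyk, K. Klause, J. Koenemann, and N. Megow. Fast combinatorial algorithms for efficient sortation. *Mathematical Programming*, 2025. arXiv:2311.05094.
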